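\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{myclaim}[theorem]{Claim}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\best}{\mathrm{best}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pos}{\mathrm{pos}}

\title{Directed cuts of every fixed size have short labels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that cuts of bounded size in a directed graph can be recognized locally. For every fixed $k$, given an $n$-vertex digraph $G$ with a source $s$, one can assign labels of polylogarithmic length to the vertices and arcs so that the labels of a vertex $v$ and of a set $F$ of at most $k$ arcs and vertices determine whether $F$ separates $s$ from $v$. The labels are computed deterministically in near-linear time and decoded in polylogarithmic time.

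This gives a single-source reachability oracle of near-linear size and polylogarithmic query time for any fixed number of failures. To our knowledge, such oracles were known only for one failure (dominator trees) and for two failures [Choudhary, ICALP 2016].

By combining the construction with the anti-isolation lemma, we obtain the same label length, size and query time for deciding whether two arbitrary vertices are strongly connected in $G-F$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Small cuts in undirected graphs are well understood. The minimal $st$-cuts of size at most $k$ live in a graph of bounded treewidth~\cite{mor}, and every graph has a tree decomposition into unbreakable parts~\cite{bisection}. This structure drives many parameterized algorithms. It also lets one \emph{recognize} a small cut without searching the graph. Unbreakable decompositions give connectivity oracles under $k$ vertex failures~\cite{separatorlogic}, and it even suffices to read short labels attached to the query vertices and the failed elements~\cite{dory,ppp,lps}.

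Pilipczuk and Wahlstr\"om~\cite{pw} took up the question of how much of this survives in digraphs. They proved that a digraph covered by its minimal $st$-cuts of size at most $k$ has bounded directed treewidth. They also observed that such a digraph can be an arbitrarily large grid, and turned the grid into a proof that \textsc{Directed Multicut} is $W[1]$-hard with four terminal pairs. Flow-augmentation~\cite{flowaug} later described the small cuts between one source and one sink, and led to an algorithm for three pairs~\cite{threepairs}. Treewidth reduction has recently been recovered for Eulerian digraphs~\cite{eulerian}. These descriptions are tied to a few fixed terminals. Applying one of them separately to every possible sink gives a structure of quadratic size.

The missing description, one that handles all sinks at once, is also a well-known problem in data structures. A \emph{single-source reachability oracle} for $k$ failures is given a vertex $v$ and a set $F$ of at most $k$ arcs or vertices, and must decide whether the source $s$ reaches $v$ in $G-F$. For $k=1$ the dominator tree~\cite{lt} has linear size and constant query time. Choudhary~\cite{choudhary} achieved the same for $k=2$, and gave labels of polylogarithmic length. For larger $k$ there are two extremes. Baswana, Choudhary, and Roditty~\cite{bcr} showed that a subgraph with $2^kn$ arcs preserves all the answers, but a query has to search that subgraph. The randomized oracle of van den Brand and Saranurak~\cite{brand} has query time polynomial in $k$, but quadratic size. Already for $k=3$, we know of no earlier oracle with near-linear size and truly sublinear query time.

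For strong connectivity the gap opens one step earlier. An optimal oracle is known for one failure~\cite{gip}. For more failures, the general results again need quadratic space~\cite{brand,bcr-scc} or a search of a sparse subgraph~\cite{hsw}.

\paragraph{Our results.}
We solve both problems, up to polylogarithmic factors, for every fixed $k$. Throughout, $G$ is a digraph with $n\ge2$ vertices and $m$ arcs, $k\ge1$ is an integer, and
\[
\lambda=k+\lceil\log_2 n\rceil .
\]
All algorithms are deterministic.

\begin{theorem}\label{thm:ss}
Given $G$, $k$ and a vertex $s$, one can compute in time $(n+m)\lambda^{\Oh(k^2)}$ a label of $\lambda^{\Oh(k^2)}$ bits for every vertex and arc, with the following property. For every vertex $v$ and every set $F$ of at most $k$ arcs and vertices, whether $s$ reaches $v$ in $G-F$ can be decided in time $\lambda^{\Oh(k)}$ from the labels of $v$ and of the elements of $F$ alone. The same queries can be answered in the same time by an oracle of size $n\lambda^{\Oh(k^2)}$.
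\end{theorem}

A little more space makes the query time constant.

\begin{theorem}\label{thm:const}
For every fixed $k$ and $\varepsilon>0$, the queries of Theorem~\ref{thm:ss} can be answered in time $\Oh(1)$ by an oracle of size $\Oh(n^{1+\varepsilon})$, constructed in time $\Oh((n+m)n^{\varepsilon})$.
\end{theorem}

Our last theorem needs no distinguished vertex.

\begin{theorem}\label{thm:scc}
Given $G$ and $k$, one can compute in time $n^2(n+m)\lambda^{\Oh(k^2)}$ a label of $\lambda^{\Oh(k^2)}$ bits for every vertex and arc, with the following property. For every set $F$ of at most $k$ arcs and vertices and all vertices $u,v\notin F$, whether $u$ and $v$ are strongly connected in $G-F$ can be decided in time $\lambda^{\Oh(k)}$ from the labels of $u$, $v$ and the elements of $F$ alone. The same queries can be answered in the same time by an oracle of size $n\lambda^{\Oh(k^2)}$.
\end{theorem}

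As a by-product, a sparse subgraph that preserves reachability from $s$ under $k$ failures can be found in near-linear time (Corollary~\ref{cor:subgraph}). The construction of~\cite{bcr} gives a smaller subgraph but takes time $\Oh(2^kmn)$.

\paragraph{Discussion.}
Two limitations of these theorems are unavoidable. First, the source in Theorem~\ref{thm:ss} cannot be part of the query: even with no failures, all-pairs reachability encodes an arbitrary bipartite graph. Second, the dependence on $k$ must be exponential, by an example from~\cite{bcr}. Take a complete binary out-tree of depth $k$ rooted at $s$, and add arbitrary arcs from its leaves to $n'$ further vertices. Deleting $k$ arcs leaves any chosen leaf as the only reachable one, so every oracle stores $2^kn'$ bits in the worst case.

The proof of Theorem~\ref{thm:ss} is an elementary induction on $k$. It works with a more general query, in which there are many sources with keys and we ask for the smallest key that reaches $v$. We take a forest of optimal paths and split it into heavy paths. To get rid of a failed arc $z$, we would like to pass to a precomputed graph in which a whole family of heavy paths, including the path $P$ through $z$, has been deleted. Every deleted arc becomes a new source, and the recursive answer tells us through which deleted arc a route arrives.

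The obstacle is that a route can leave and re-enter $P$ linearly many times, so tracing it back one deleted arc at a time is too slow. We therefore divide the part of $P$ after $z$ into logarithmically many blocks. At any moment only $\Oh(k)$ blocks contain a failure or are partly explored. We restore those blocks, so that a single recursive call follows all movement among them. The graph we need is described by $\Oh(k)$ digits of the address of $z$, and hence there are only polylogarithmically many graphs to precompute.

Heavy paths are due to Sleator and Tarjan~\cite{st}, and have been used for directed failures before~\cite{choudhary,bcr-scc}. Theorem~\ref{thm:scc} is reduced to Theorem~\ref{thm:ss} with two known ideas. One is the argument behind Marx's anti-isolation lemma, as presented in~\cite{pw}. The other is a hierarchy of unbreakable sets~\cite{lps}, which Hoppenworth, Saranurak, and Wang~\cite{hsw} combined with important separators to construct sparse strong connectivity preservers.

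\paragraph{Organization and notation.}
Theorems~\ref{thm:ss} and~\ref{thm:const} are proved in Section~\ref{sec:ss}, and Theorem~\ref{thm:scc} in Section~\ref{sec:scc}.

Digraphs have no parallel arcs, and every vertex reaches itself. We write $V(H)$ and $A(H)$ for the vertices and arcs of $H$, and $\delta(R)$ for the set of arcs leaving a vertex set $R$. Running times refer to the word RAM, and the decoder has random access to the labels it is given.

It suffices to consider failures of arcs. Indeed, replace each vertex $x$ by an arc $(x^-,x^+)$, where $x^-$ inherits the arcs entering $x$ and $x^+$ those leaving $x$. The failure of $x$ becomes the failure of this arc. We then ask whether $s^-$ reaches $v^+$, or whether $u^+$ and $v^+$ are strongly connected. From now on $F$ is a set of arcs.

\section{Labels for single-source cuts}\label{sec:ss}

A \emph{keyed digraph} is a digraph $H$ with a finite set of \emph{entries}. Each entry has a \emph{location} in $V(H)$ and a \emph{key} from a totally ordered set. An entry reaches a vertex if its location does. For $v\in V(H)$ and $F\subseteq A(H)$, let
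\[
\best_H(v,F)=\text{the smallest key of an entry that reaches $v$ in $H-F$},
\]
or $\infty$ if there is no such entry. Put $\val(v)=\best_H(v,\emptyset)$. Theorem~\ref{thm:ss} concerns the case of one entry, located at $s$.

Let $N=2^kn$, and fix integers $b\ge2$ and $L\ge1$ with $b^L\ge N$. Numbers in $\{0,\ldots,N-1\}$ are written with $L$ digits in base $b$, where digit $j$ has weight $b^j$. On a first reading one may take $b=2$.

\paragraph{Construction.}
Let $H$ be a keyed digraph with at most $N$ vertices. We define a collection of keyed digraphs, called the \emph{children} of $H$.

An \emph{optimal forest} of $H$ is a forest of out-trees in $H$ that spans the vertices with finite $\val$, such that the root of each tree is the location of an entry whose key equals $\val(x)$ for every vertex $x$ of the tree. To find one, take the entries in increasing order of keys, and from each location not yet visited run a search through the unvisited vertices. Fix an optimal forest $T$. For an arc $e$ of $T$, let $\val(e)$ be the common value of its endpoints.

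For every non-leaf vertex of $T$, choose one outgoing arc of $T$ that leads to a largest subtree and call it \emph{heavy}. The other arcs of $T$ are \emph{light}. Partition the arcs of $T$ into directed paths, the \emph{heavy paths}, by letting every arc be followed by the heavy arc that leaves its head, if there is one. Thus a heavy path starts with a light arc or at a root. The \emph{root path} of an arc $e$ is the path of $T$ from the root to the head of $e$. The \emph{depth} of $e$ is the number of light arcs on its root path. It is at most $\log_2N$ and is constant along each heavy path. We will use the following consequence of the definition:
\begin{equation}\label{eq:depth}
\text{every arc on the root path of $e$ lies on the heavy path of $e$ or has smaller depth than $e$.}
\end{equation}

Number the heavy paths from $0$, and number the arcs of each heavy path from $0$ in their order. For an arc $e$ of $T$, let $\id(e)$ be the number of its heavy path and $\pos(e)$ its position on that path. The $2L$ digits of $\id(e)$ and $\pos(e)$ form the \emph{address} of $e$.

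For an arc $z$ of $T$ and $0\le j<L$, let $W_j(z)$ consist of the arcs $e$ after $z$ on its heavy path such that $j$ is the most significant digit in which $\pos(e)$ and $\pos(z)$ differ. The nonempty sets $W_j(z)$ are the \emph{blocks} of $z$. In increasing order of $j$, they partition the part of the heavy path after $z$ into consecutive subpaths. Moreover, $W_j(z)$ is a final segment of the subpath formed by the arcs $e$ of this heavy path with
\begin{equation}\label{eq:range}
\lfloor \pos(e)/b^{j+1}\rfloor=\lfloor \pos(z)/b^{j+1}\rfloor .
\end{equation}
A block is determined by its first arc, because $j$ is the least significant nonzero digit of the position of that arc. So there are at most $|V(H)|$ distinct blocks over all $z$. Every arc lies in at most $bL$ of them.

Let $H^+$ be obtained from $H$ by adding, for every block $W$, a \emph{collector} vertex $c_W$ with an incoming arc from the tail of each arc of $W$. Collectors have no outgoing arcs, and $|V(H^+)|\le2|V(H)|$.

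A \emph{slice} is specified by a depth $d$, a set $J$ of at most $2k$ of the $2L$ digit places, and a digit for each place in $J$. It is the set $S$ of all arcs of $T$ of depth $d$ whose addresses have the specified digits. For every slice $S$ we create several children, all with underlying digraph $H^+-S$. Their entries are of two kinds:
\begin{itemize}
\item every entry of $H$, called an \emph{old} entry, whose \emph{value} is its key in $H$;
\item every arc $e\in S$, located at the head of $e$, whose \emph{value} is $\val(e)$.
\end{itemize}
The keys in a child are quadruples, compared lexicographically. An old entry of value $\kappa$ always has key $(\kappa,-1,0,0)$. The children differ in how they treat the arcs of $S$.
\begin{itemize}
\item For $-1\le j<L$, the child of \emph{type $j$} gives $e\in S$ the key
\[
\bigl(\val(e),\ \id(e),\ \lfloor \pos(e)/b^{j+1}\rfloor,\ -\pos(e)\bigr).
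\]
In particular, type $-1$ orders the arcs of one heavy path by increasing position.
\item For $0\le i<L$ and $0\le a<b$, the child of \emph{type $(i,a)$} is the child of type $-1$ without those entries $e\in S$ for which digit $i$ of $\id(e)$ equals $a$.
\end{itemize}
A key reveals the value of its entry, whether the entry is old, and, if it is not, its address. The number of children is at most
\begin{equation}\label{eq:delta}
\Delta=(1+\log_2N)\,(2bL+1)^{2k}\,(1+L+bL).
\end{equation}

\paragraph{From the children to an answer.}
If no arc of $F$ lies in $T$, then $\best_H(v,F)=\val(v)$. The next lemma handles all other queries by removing one failure.

\begin{lemma}\label{lem:step}
Let $v\in V(H)$, and let $F$ be a set of at most $k$ arcs of $H$, at least one of which lies in $T$. There is an arc $z\in F\cap A(T)$ such that $\best_H(v,F)$ can be computed with at most $(L+1)^2(2L+1)$ adaptive queries of the form $\best_{H'}(x,F\setminus\{z\})$. Here $H'$ is a child of $H$ that contains all arcs of $F\setminus\{z\}$, and $x$ is either $v$ or the collector of a block of $z$.

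Apart from the answers to these queries, the computation and the choice of $z$ use only the depths and addresses of the arcs in $F\cap A(T)$ and the lengths of their heavy paths.
\end{lemma}

\begin{proof}
Let $d$ be the smallest depth of an arc in $F\cap A(T)$. Let $P$ be a heavy path of depth $d$ that meets $F$, and let $z$ be the first arc of $F$ on $P$. In this proof a block always means a block $W_j=W_j(z)$ of $z$.

A block is \emph{damaged} if it contains an arc of $F$. A \emph{run} is a maximal sequence of consecutive undamaged blocks. The arcs of a run form a path in $H-F$. At most $k-1$ blocks are damaged, so there are at most $k$ runs.

The algorithm works in rounds. It maintains a set of \emph{marked} undamaged blocks, initially empty, with the invariant that
\begin{equation}\label{eq:inv}
\text{every marked block contains an arc whose head reaches $v$ in $H-F$.}
\end{equation}
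In a run with a marked block, the last marked block is \emph{active} and all blocks of the run before it are \emph{absorbed}. Undamaged blocks that are neither active nor absorbed are \emph{fresh}. Let $X$ consist of $v$ and the tails of all arcs in absorbed blocks. By following the runs and using~\eqref{eq:inv}, we see that every vertex of $X$ reaches $v$ in $H-F$.

At the start of a round, form a set $J$ of digit places as follows. For each damaged or active block $W_j$, include place $j$ of the position. For each arc of $F\cap A(T)$ of depth $d$ outside $P$, include one place in which its path number differs from $\id(z)$. Then $|J|\le(k-1)+k$. Let $S$ be the slice of all arcs of depth $d$ whose addresses agree with that of $z$ on $J$.

By the choice of $J$, the slice $S$ avoids all damaged and active blocks, and all heavy paths other than $P$ that meet $F$. In particular, $S\cap F=\{z\}$. Consider the entries of the children for $S$. Call an entry \emph{clean} if it is old, lies outside $P$, or lies on $P$ before $z$. Every other entry is $z$ or lies in an absorbed or fresh block.

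Call an entry \emph{live} if it reaches a vertex of $X$ in $H-S-F$. Equivalently, it reaches $v$ or the collector of an absorbed block in $(H^+-S)-(F\setminus\{z\})$. Hence, in any child for $S$, we can find the smallest key of a live entry with at most $L+1$ queries of the permitted form.

\begin{myclaim}\label{cl:upper}
Every clean live entry has value at least $\best_H(v,F)$.
\end{myclaim}
\begin{proof}
A live entry reaches $X$, and hence $v$, in $H-F$. This proves the claim for old entries. Let $e\in S$ be clean and live. No arc of $F$ lies on the heavy path of $e$ at or before $e$, and no arc of $F\cap A(T)$ has depth less than $d$. By~\eqref{eq:depth}, the root path of $e$ avoids $F$. So an entry of $H$ with key $\val(e)$ reaches the head of $e$, and then $v$, in $H-F$.
\end{proof}

\begin{myclaim}\label{cl:lower}
If $\best_H(v,F)\ne\infty$, then some live entry of value at most $\best_H(v,F)$ is clean or lies in a fresh block.
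\end{myclaim}
\begin{proof}
Take an entry $\sigma$ of $H$ with key $\best_H(v,F)$ and a path from its location to $v$ in $H-F$. Let $Q$ be the initial part of this path up to its first vertex in $X$. If $Q$ has no arc of $S$, then $\sigma$ is live and clean.

Otherwise let $e$ be the last arc of $S$ on $Q$. Then $e$ is live. Since $\sigma$ reaches the tail of $e$, we have $\val(e)\le\best_H(v,F)$. We have $e\ne z$ because $Q$ avoids $F$. Finally, the tail of $e$ is not in $X$, so $e$ is not in an absorbed block.
\end{proof}

A round has three steps.

\emph{Step 1.} Find the smallest live entry in the child of type $-1$. If there is none, return $\infty$, which is correct by Claim~\ref{cl:lower}. If it is clean, return its value. This is correct by the two claims, since no live entry has a smaller value.

Otherwise this entry lies on $P$, at or after $z$. It follows that no live entry lies on $P$ before $z$. It also follows that the smallest live entry lies on $P$ in the child of every type $j\ge0$, because the first two coordinates of a key do not depend on $j$.

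\emph{Step 2.} For each fresh block $W_j$, find the smallest live entry $e$ in the child of type $j$. If $e\in W_j$, mark $W_j$ and start a new round. Invariant~\eqref{eq:inv} is preserved because $e$ is live.

We check that this test succeeds whenever $W_j$ contains a live entry $e'$. We know that $e$ lies on $P$ and that $\pos(e)\ge\pos(z)$. The key of $e$ is at most the key of $e'$, and $e'$ satisfies~\eqref{eq:range}. So $e$ satisfies~\eqref{eq:range} as well, and the last coordinate of the keys gives $\pos(e)\ge\pos(e')$. Since $W_j$ is a final segment of the subpath defined by~\eqref{eq:range}, we get $e\in W_j$.

\emph{Step 3.} If Step~2 marks nothing, then no fresh block contains a live entry. By the two claims, $\best_H(v,F)$ is the smallest value of a clean live entry, or $\infty$ if there is none. By Step~1, the clean live entries are exactly the live entries that are not arcs of $P$.

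For $0\le i<L$, let $a_i$ be digit $i$ of $\id(z)$. Each child of type $(i,a_i)$ omits all entries on $P$, and every other entry is present in at least one of these $L$ children. Find the smallest live entry in each of them, and return the smallest value found, or $\infty$ if nothing is found.

Every round except the last decreases the number of fresh blocks, so there are at most $L+1$ rounds. A round examines at most $2L+1$ children, with at most $L+1$ queries for each. All decisions depend only on the keys returned and on the information listed in the statement.
\end{proof}

\paragraph{From the recursion to labels.}
Build a \emph{recursion tree} whose nodes are keyed digraphs. The root is $G$ with one entry at $s$, and every node at distance less than $k$ from the root has the children defined above. The number of vertices at most doubles from a node to a child, so every node has at most $N$ vertices, as the construction requires. The tree has $M\le2\Delta^k$ nodes. Each node has at most $m+bLN$ arcs and $\Oh(N)$ entries, and each key has $\Oh(k\log N)$ bits.

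To evaluate $\best_H(v,F)$ at a node $H$, return $\val(v)$ if $F$ avoids the optimal forest of $H$. Otherwise apply Lemma~\ref{lem:step} and answer its queries recursively. Each recursive call has one failure fewer, so $F$ is empty at distance $k$ from the root. The total number of calls is $(L+1)^{\Oh(k)}$.

\begin{proof}[Proof of Theorems~\ref{thm:ss} and~\ref{thm:const}]
The oracle stores the following at every node. For each vertex it stores $\val$ and the arc of the optimal forest entering that vertex, if any. For each arc of the forest it stores the depth, the address, the length of the heavy path, and the names of the at most $L$ collectors of its blocks. This is all that the query algorithm reads. It takes $MN(kL)^{\Oh(1)}$ words. Constructing a node takes a sort of its entries and a graph search, so the total construction time is $M(m+bLN)(kL\log N)^{\Oh(1)}$.

We now distribute this information into labels. The label of a vertex $x$ at a node $H$ lists $\val(x)$ at $H$ and at all descendants of $H$. A vertex of $G$ receives its label at the root. For an arc $e$ of $G$ and each node $H$, the label of $e$ says whether $e$ lies in the optimal forest of $H$. If it does, the label also contains the depth and address of $e$, the length of its heavy path, and the labels of the collectors of its blocks at all children of $H$. Every node has at most $k$ proper ancestors, so a label consists of $\Oh(kLM)$ keys and numbers.

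In Lemma~\ref{lem:step}, the target of a recursive call is the current target or the collector of a block of a failed arc. By induction, the label of the target of every call is contained in the label of $v$ or of an arc of $F$. So these labels suffice to run the query algorithm.

For Theorem~\ref{thm:ss}, take $b=2$ and $L=\lceil\log_2N\rceil=\Oh(\lambda)$. Then~\eqref{eq:delta} gives $M=\lambda^{\Oh(k^2)}$, and all the stated bounds follow.

For Theorem~\ref{thm:const}, take $L=\lceil6k^2/\varepsilon\rceil$ and $b=\lceil N^{1/L}\rceil$. As $k$ and $L$ are constants, a query takes constant time. Moreover $b=\Oh(n^{\varepsilon/6})$ and
\[
M=\Oh\bigl(b^{k(2k+1)}\log^kn\bigr)=\Oh\bigl(n^{\varepsilon/2}\log^kn\bigr),
\]
which gives the stated size and construction time.
\end{proof}

\begin{corollary}\label{cor:subgraph}
In time $(n+m)\lambda^{\Oh(k^2)}$ one can find a spanning subgraph $G'$ of $G$ with maximum in-degree $\lambda^{\Oh(k^2)}$ such that, for every set $F$ of at most $k$ arcs, $s$ reaches the same vertices in $G'-F$ as in $G-F$.
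\end{corollary}
\begin{proof}
Take $b=2$, and keep the arcs of $G$ that lie in the optimal forest of some node. At most $M$ of them enter any vertex. Delete all other arcs of $G$ from every node. Each forest survives and remains optimal, so the result is a recursion tree for $G'$. The query algorithm ignores failed arcs that lie in no forest. It therefore gives the same answer for $(v,F)$ in $G$ as for $(v,F\cap A(G'))$ in $G'$.
\end{proof}

\section{Labels for strong connectivity}\label{sec:scc}

To prove Theorem~\ref{thm:scc}, we cover all strong components that can arise after $k$ failures by rooted vertex sets with small overlap.

We need important separators, in the following form. For a vertex $x$ and a vertex set $Y$, an \emph{$(x,Y)$-region} is a set $R$ with $x\in R$ and $R\cap Y=\emptyset$ such that $x$ reaches every vertex of $R$ in $G[R]$. It is \emph{important} if there is no $(x,Y)$-region $R'\supsetneq R$ with $|\delta(R')|\le|\delta(R)|$. By definition, every region with at most $p$ leaving arcs is contained in an important region with at most $p$ leaving arcs.

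\begin{lemma}[{\cite{chm}; see also~\cite[Chapter~8]{book}}]\label{lem:imp}
There are at most $4^p$ important $(x,Y)$-regions $R$ with $|\delta(R)|\le p$, and they can be listed in time $2^{\Oh(p)}(n+m)$.
\end{lemma}

The next statement is a variant of the anti-isolation lemma, and has the same proof~\cite{pw}.

\begin{lemma}\label{lem:anti}
Given $u\in V(G)$ and $X\subseteq V(G)$, one can compute in time $2^{\Oh(k)}(n+m)$ a set $K^+(u)\subseteq X$ of size at most $2k\cdot16^k$ with the following property. If $|F|\le k$ and $u$ reaches at most $k$ vertices of $X$ in $G-F$, then all these vertices belong to $K^+(u)$.
\end{lemma}
\begin{proof}
Add a vertex $t$ and an arc $(x,t)$ for every $x\in X$. Let $K^+(u)$ be the union of the sets $R\cap X$ over all important $(u,\{t\})$-regions $R$ with $|\delta(R)|\le2k$. Each vertex of $R\cap X$ contributes an arc to $\delta(R)$, so Lemma~\ref{lem:imp} gives the size bound.

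For $F$ as in the statement, the set of vertices reached by $u$ in $G-F$ is a $(u,\{t\})$-region. Its leaving arcs are arcs of $F$ and at most $k$ arcs to $t$. Hence it is contained in one of the regions $R$.
\end{proof}

Let $K^-(u)$ denote the corresponding set for the reversed digraph. Call a set $X$ \emph{balanced} if every strong component of $G-X$ has at most $|V(G)|/2$ vertices. The following lemma finds a balanced set to which Lemma~\ref{lem:anti} applies. Its exchange argument follows~\cite{lps,hsw}.

\begin{lemma}\label{lem:balanced}
In time $2^{\Oh(k)}n^2(n+m)$ one can find a balanced set $X$ and a set $Y\subseteq X$ with $|Y|\le2k+1$ such that the following holds. If $|F|\le k$ and $C$ is a strong component of $G-F$ that meets $X$ but not $Y$, then in $G-F$ at most $k$ vertices of $X$ are reachable from $C$, or at most $k$ vertices of $X$ reach $C$.
\end{lemma}
\begin{proof}
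Start with $X=V(G)$, and let $Y$ be any subset of $X$ of size $\min(|X|,2k+1)$. For every vertex $x$ and every $Y'\subseteq Y$ of size $k+1$, list the important $(x,Y')$-regions with at most $k$ leaving arcs. Do this both in $G$ and in its reverse.

Suppose that a listed region $R$ contains at least $k+1$ vertices of $X$. Its complement does too, as it contains $Y'$. Let $B$ be the smaller of $R$ and $V(G)\setminus R$, and let $Z$ contain one endpoint of each of the at most $k$ leaving arcs. Put $X'=(X\setminus B)\cup Z$, so that $|X'|<|X|$. Every strong component of $G-X'$ lies in $B$ or is disjoint from $B$. In the first case it has at most $|V(G)|/2$ vertices. In the second case it avoids $X$, and so lies in a strong component of $G-X$. Thus $X'$ is balanced. Replace $X$ by $X'$, choose a new $Y$, and repeat. This happens at most $n$ times.

Now suppose that no listed region contains $k+1$ vertices of $X$, and let $F$ and $C$ be as in the statement. Then $X\ne Y$, so $|Y|=2k+1$. Fix $x\in C$. Let $R^+$ be the set of vertices reachable from $x$ in $G-F$, and $R^-$ the set of vertices that reach $x$ in $G-F$. Since $R^+\cap R^-=C$ avoids $Y$, one of these two sets avoids a set $Y'$ of $k+1$ vertices of $Y$. It is then an $(x,Y')$-region with at most $k$ leaving arcs, in $G$ or in its reverse. So it is contained in a listed region, and has at most $k$ vertices of $X$.
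\end{proof}

\begin{lemma}\label{lem:cover}
In time $2^{\Oh(k)}n^2(n+m)$ one can compute a family $\mathcal{C}$ of pairs $(r,U)$ with $r\in U\subseteq V(G)$ such that
\begin{enumerate}
\item every vertex lies in $U$ for at most $2^{\Oh(k)}\log n$ pairs $(r,U)\in\mathcal{C}$;
\item if $|F|\le k$ and $C$ is a strong component of $G-F$, then $r\in C\subseteq U$ for some $(r,U)\in\mathcal{C}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $X$ and $Y$ from Lemma~\ref{lem:balanced}, and compute $K^+(u)$ and $K^-(u)$ with respect to $X$ for every vertex $u$. Add to $\mathcal{C}$ the pair $(y,V(G))$ for every $y\in Y$, and the pair $(x,U_x)$ for every $x\in X$, where
\[
U_x=\{x\}\cup\{u: x\in K^+(u)\cup K^-(u)\}.
\]
Then recurse on the subgraph induced by each strong component of $G-X$. A one-vertex graph is covered by a single pair.

The number of vertices at least halves in each recursive call, and the subgraphs at one level of the recursion are disjoint. At each level a vertex is placed in $2^{\Oh(k)}$ sets. This proves the first property and the time bound.

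Let $C$ be a strong component of $G-F$. If $C$ contains some $y\in Y$, use $(y,V(G))$. If $C$ avoids $Y$ and contains some $x\in X$, then Lemmas~\ref{lem:balanced} and~\ref{lem:anti} give $x\in K^+(u)\cup K^-(u)$ for every $u\in C$, so we can use $(x,U_x)$. If $C$ avoids $X$, then it lies in a strong component $D$ of $G-X$. It is then a strong component of $G[D]-F$, and is covered by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scc}]
For every $(r,U)\in\mathcal{C}$, apply Theorem~\ref{thm:ss} with source $r$ to $G[U]$ and to its reverse. By Lemma~\ref{lem:cover}, two vertices $u$ and $v$ are strongly connected in $G-F$ if and only if there is a pair $(r,U)\in\mathcal{C}$ with $u,v\in U$ such that, in $G[U]-F$, the vertex $r$ reaches both $u$ and $v$ and is reached by both. Each of the $2^{\Oh(k)}\log n$ pairs with $u,v\in U$ is tested with four single-source queries.

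The label of a vertex or arc lists the pairs $(r,U)$ for which it lies in $G[U]$, together with its two labels for each such pair. A failed arc outside $G[U]$ is ignored when that pair is tested. By the first property in Lemma~\ref{lem:cover}, the label length, oracle size and query time exceed those of Theorem~\ref{thm:ss} by a factor of $2^{\Oh(k)}\log^{\Oh(1)}n=\lambda^{\Oh(k)}$.
\end{proof}

\section{Conclusions}\label{sec:conc}

Small directed cuts do not admit treewidth reduction, but we have shown that they share another property of their undirected counterparts: short labels suffice to recognize them. This holds for all sinks at once, and for strong connectivity between all pairs.

Two questions remain. First, the exponent of $\log n$ in our bounds grows with $k$. Are there labels of $f(k)\log^{\Oh(1)}n$ bits, or an oracle of size $f(k)\,n$ with query time $f(k)$? The lower bound in the introduction leaves room for $f(k)=2^{\Oh(k)}$.

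Second, our labels recognize a given cut but do not search for one. The hardness result of~\cite{pw} shows that searching is much harder when four sources are involved. For one source there is no such obstacle. Can one find, for fixed $k$ and in near-linear total time, all vertices that can be separated from $s$ by at most $k$ arcs?

\begin{thebibliography}{99}

\bibitem{bcr}
S.~Baswana, K.~Choudhary, and L.~Roditty.
Fault-tolerant subgraph for single-source reachability: General and optimal.
\emph{SIAM J. Comput.}, 47(1), 2018.

\bibitem{bcr-scc}
S.~Baswana, K.~Choudhary, and L.~Roditty.
An efficient strongly connected components algorithm in the fault tolerant model.
\emph{Algorithmica}, 81(3), 2019.

\bibitem{brand}
J.~van den Brand and T.~Saranurak.
Sensitive distance and reachability oracles for large batch updates.
In \emph{FOCS}, 2019.

\bibitem{chm}
R.~Chitnis, M.~Hajiaghayi, and D.~Marx.
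Fixed-parameter tractability of directed multiway cut parameterized by the size of the cutset.
\emph{SIAM J. Comput.}, 42(4):1674--1696, 2013.

\bibitem{choudhary}
K.~Choudhary.
An optimal dual fault tolerant reachability oracle.
In \emph{ICALP}, 2016.

\bibitem{book}
M.~Cygan, F.~V. Fomin, \L.~Kowalik, D.~Lokshtanov, D.~Marx, M.~Pilipczuk, M.~Pilipczuk, and S.~Saurabh.
\emph{Parameterized Algorithms}. Springer, 2015.

\bibitem{bisection}
M.~Cygan, D.~Lokshtanov, M.~Pilipczuk, M.~Pilipczuk, and S.~Saurabh.
Minimum bisection is fixed parameter tractable.
In \emph{STOC}, 2014.

\bibitem{dory}
M.~Dory and M.~Parter.
Fault-tolerant labeling and compact routing schemes.
In \emph{PODC}, 2021.

\bibitem{eulerian}
E.~Galby, R.~Sharma, and B.~van der Steenhoven.
Tractability of hard digraph cut problems on Eulerian instances: Treewidth reduction and reducing CMSO to unbreakable Eulerian instances.
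arXiv:2610.16869, 2026.

\bibitem{gip}
L.~Georgiadis, G.~F. Italiano, and N.~Parotsidis.
Strong connectivity in directed graphs under failures, with applications.
\emph{SIAM J. Comput.}, 49(5), 2020.

\bibitem{threepairs}
M.~Hatzel, L.~Jaffke, P.~T. Lima, T.~Masa\v{r}\'{\i}k, M.~Pilipczuk, R.~Sharma, and M.~Sorge.
Fixed-parameter tractability of Directed Multicut with three terminal pairs parameterized by the size of the cutset: twin-width meets flow-augmentation.
In \emph{SODA}, 2023.

\bibitem{hsw}
G.~Hoppenworth, T.~Saranurak, and B.~Wang.
Near-optimal fault-tolerant strong connectivity preservers.
In \emph{FOCS}, 2025.

\bibitem{flowaug}
E.~J. Kim, S.~Kratsch, M.~Pilipczuk, and M.~Wahlstr\"om.
Directed flow-augmentation.
In \emph{STOC}, 2022.

\bibitem{lt}
T.~Lengauer and R.~E. Tarjan.
A fast algorithm for finding dominators in a flowgraph.
\emph{ACM Trans. Program. Lang. Syst.}, 1(1), 1979.

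\bibitem{lps}
Y.~Long, S.~Pettie, and T.~Saranurak.
Connectivity labeling schemes for edge and vertex faults via expander hierarchies.
In \emph{SODA}, 2025.

\bibitem{mor}
D.~Marx, B.~O'Sullivan, and I.~Razgon.
Finding small separators in linear time via treewidth reduction.
\emph{ACM Trans. Algorithms}, 9(4):30, 2013.

\bibitem{ppp}
M.~Parter, A.~Petruschka, and S.~Pettie.
Connectivity labeling and routing with multiple vertex failures.
In \emph{STOC}, 2024.

\bibitem{separatorlogic}
M.~Pilipczuk, N.~Schirrmacher, S.~Siebertz, S.~Toru\'nczyk, and A.~Vigny.
Algorithms and data structures for first-order logic with connectivity under vertex failures.
In \emph{ICALP}, 2022.

\bibitem{pw}
M.~Pilipczuk and M.~Wahlstr\"om.
Directed multicut is $W[1]$-hard, even for four terminal pairs.
In \emph{SODA}, 2016. Full version: arXiv:1507.02178.

\bibitem{st}
D.~D. Sleator and R.~E. Tarjan.
A data structure for dynamic trees.
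\emph{J. Comput. Syst. Sci.}, 26(3), 1983.

\end{thebibliography}

\end{document}
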